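\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dbar}{\bar\partial}
\newenvironment{proof}{{\bf Proof. }}{\hfill$\square$ \vskip .5cm}

\begin{document}
\title{Dominos and the Gaussian free field\\ for general boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the height fluctuations of a uniform domino tiling converge to the
Gaussian free field on any sequence of simply connected regions whose boundary
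height stays within bounded, or slowly growing, distance of a limit shape
without frozen regions. Nothing else is assumed about the shape of the boundary.
In particular the result holds for regions made of $2\times2$ blocks.
\end{abstract}

\noindent keywords: dimer model, domino tiling, Gaussian free field,
Kenyon--Okounkov conjecture.

\section{Introduction}
By a {\bf polyomino} we mean a bounded, simply connected open set $P\subset\C$
whose boundary is a union of edges of $\Z^2$. Slits are allowed, and a boundary
vertex is counted once for each side from which it can be reached. Color the
lattice squares black and white as on a checkerboard. A {\bf domino tiling}
groups the squares of $P$ in pairs, each pair sharing an edge inside $P$; such an
edge is {\bf covered}. The {\bf height function} $h$ of the tiling \cite{Thu} is
defined on the vertices. Along an edge with a white square on its left, $h$
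increases by $1$ if the edge is not covered and decreases by $3$ if it is. Once
the additive constant is fixed, the values of $h$ on $\partial P$ are the same
for all tilings.

Kenyon \cite{K01} proved that the fluctuations of $h$ under the uniform measure
converge to the Gaussian free field when the polyominos are Temperleyan. His
proof uses a boundary condition for the inverse Kasteleyn matrix that is lost
under very small changes of the boundary. We show that the conclusion requires
only a bound on the boundary height.

Let $P_\eps$ be a family of polyominos, let $N=1/\eps$, and let $d(x)$ be the
distance from $x$ to $\partial P_\eps$. A family of functions on the boundary
vertices is {\bf $\beta$-tame} if it extends to functions $u$ on all vertices
with
\begin{equation}\label{tame}
|u(x)-u(x')|\le M(1+d(x))^{\beta-1}\qquad\mbox{for neighbors }x,x',
\end{equation}
where $M$ does not depend on $\eps$. Bounded functions are $\beta$-tame for every
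$\beta>0$. By Whitney's extension, functions whose increments between boundary
vertices $x,y$ are $O((1+|x-y|)^\beta)$ are $\beta$-tame.

\begin{thm}\label{main}
Let $h_*$ be a liquid limit shape on an open set $V$, and let $V_0\subset V$ be
compact. There is $\beta>0$ with the following property. Let $P_\eps$ be tileable
polyominos such that $\eps P_\eps\subset V_0$ converges to a domain $U$ in the
Carath\'eodory sense, and suppose that the boundary values of
$h(x)-Nh_*(\eps x)$ are $\beta$-tame. Then for every continuous $\phi$ with
compact support in $U$,
$$X_\eps(\phi)=\eps^2\sum_x\phi(\eps x)\bigl(h(x)-\E h(x)\bigr)$$
tends in distribution to $\frac4{\sqrt\pi}\int_U\phi\,{\cal F}$, where ${\cal F}$
is the free field on $U$ in the complex structure of $h_*$. If the area of
$\eps P_\eps$ tends to that of $U$, the same holds for every bounded continuous
$\phi$ on $U$.
\end{thm}

Liquid limit shapes and their complex structures are defined in
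section~\ref{shapes}. Every affine function of non-extremal slope is one, and for
$h_*=0$ the complex structure is the usual one. If $\xi$ maps $U$ conformally,
for this structure, onto the upper half-plane $\H$, the {\bf free field}
${\cal F}$ is the centered Gaussian generalized function with covariance
$${\cal G}(x,y)=\frac1{2\pi}\log\left|\frac{\xi(x)-\overline{\xi(y)}}{\xi(x)-\xi(y)}\right|.$$

\noindent{\bf Remarks.}

\noindent{\bf 1.} For $h_*=0$ the theorem applies to all tileable polyominos with
bounded boundary height. These include the {\bf even domains}, made of
$2\times2$ blocks, whose boundary height takes three values. Convergence for even
domains is a problem that goes back to \cite[section 8]{K00}. It is stated by
Russkikh \cite{R2}, and Chelkak and Deiman \cite{CD} single it out as unsolved.

\noindent{\bf 2.} Convergence was known for Temperleyan domains \cite{K01},
including rough ones (Berestycki, Laslier and Ray \cite{BLR}), and for piecewise
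Temperleyan and hedgehog domains (Russkikh \cite{R1,R2}). Hedgehog domains are
even. In the other cases the boundary height is $\pm\frac2\pi$ times the winding
of the boundary, up to $O(1)$, and the winding is tame (section~\ref{signs}). So
on the square lattice all these boundary conditions are covered by
Theorem~\ref{main}.

\noindent{\bf 3.} For general $h_*$ the limit is the one conjectured by Kenyon and
Okounkov \cite{KO}. For lozenge tilings without frozen regions, Kenyon \cite{K08}
and Laslier \cite{L21} obtained it for specially constructed approximating
domains, and Laslier \cite{L19} showed that local statistics are stable under
bounded changes of the boundary height. For polygons, which have frozen regions,
see \cite{BGG,Hua}. Chelkak, Laslier and Russkikh \cite{CLR} gave a general
criterion that assumes a bound on the inverse Kasteleyn matrix and the vanishing
of the height correlations at the boundary. Most of our work goes into proving
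estimates of these two kinds.

\noindent{\bf 4.} We do not prove the full conjecture. Frozen regions are
excluded, and we cannot replace tameness by a boundary error $o(N)$, which allows
frozen regions of mesoscopic size. The exponent $\beta$ is small and we have not
tried to compute it.

\noindent{\bf 5.} The proof never identifies a discrete boundary condition. A
count of sign changes shows that each column of the inverse Kasteleyn matrix is a
discrete holomorphic function without zeros, whose argument is known on the
boundary up to $O(1)$. This turns out to be enough. The geometry we use is that of
the T-graphs of Kenyon and Sheffield \cite{KS} and the t-holomorphic functions of
\cite{CLR}. Gauge functions of WKB type appear in \cite{K08,L21}. The count of
sign changes is of the kind used in \cite{GGT} for Tutte's theorem, and the
length--area method is familiar from circle packing \cite{RS}.

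\section{Background and preliminaries}
\subsection{Limit shapes and approximation}\label{shapes}
Let $V\subset\C$ be open and simply connected, with coordinates $x=x_1+ix_2$. A
{\bf liquid limit shape} is a function $h_*=\frac4\pi\Im S$, where $S:V\to\C$ is
real-analytic and $p=\partial_1S$, $q=\partial_2S$ satisfy
\begin{equation}\label{burgers}
\sinh p+i\sinh q=0,\qquad |\Im p|+|\Im q|<\pi/2 .
\end{equation}
This is the complex Burgers form \cite{KO} of the Euler--Lagrange equation of
\cite{CKP}. The inequality says that $|\partial_1h_*|+|\partial_2h_*|<2$, that
is, the slope is nowhere extremal.

Put $D=\cosh p\,\partial_1+i\cosh q\,\partial_2$. By (\ref{burgers}),
$\Re(\overline{\cosh p}\cosh q)>0$. By uniformization there is an
orientation-preserving analytic diffeomorphism $Z$ from $V$ to a plane domain with
$DZ=0$. This coordinate defines the {\bf complex structure} of $h_*$. There is a
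nonvanishing function $A$ such that
$$dZ=A^2(\cosh q\,dx_1+i\cosh p\,dx_2).$$
When $S=0$ we take $Z(x)=x$ and $A=1$.

Carath\'eodory convergence means that every compact subset of the simply connected
domain $U$ lies in $\eps P_\eps$ for small $\eps$, and that every point of
$\partial U$ is a limit of boundary points of $\eps P_\eps$.

From now on we write $P=P_\eps$ and work in lattice units: $S(x)$, $Z(x)$,
$h_*(x)$ stand for $NS(\eps x)$, $NZ(\eps x)$, $Nh_*(\eps x)$, while $p,q,A$ are
evaluated at $\eps x$. Thus $h=h_*+u$ on $\partial P$. The words holomorphic,
harmonic and conformal, and the symbols $\dbar$ and $\xi'=d\xi/dZ$, refer to the
coordinate $Z$, which is uniformly bi-Lipschitz. Constants $c,C$ may depend on
$h_*,V_0,M$ but not on $\eps$, which is small. The letter $L$ denotes a large
constant that may increase from one statement to the next.

Let $\rho$ be the hyperbolic distance in $P$, and let $\xi:P\to\H$ be conformal.
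We use Koebe's distortion theorem, in particular $d\,|\xi'|\asymp\Im\xi$. We also
use Beurling's estimate: if $\xi(y)=i$, a connected subset of $P$ of diameter at
most $t$, within distance $t$ of $\partial P$, has an image of spherical diameter
$O(\sqrt{t/d(y)})$. See \cite{Pom}.

\subsection{The Kasteleyn matrix}
We first remove the edges that no tiling covers. The first half of the following
proof is standard.

\begin{lemma}\label{cut}
By cutting along edges that no tiling covers, all within distance $O(1)$ of
$\partial P$, we can split $P$ into polyominos in which every interior edge is
covered by some tiling.
\end{lemma}
\begin{proof}
Direct each edge so that its white square is on the left, and fix a tiling.
Suppose that no tiling covers the interior edge $x\to y$. Let $Y$ be the set of
vertices that can be reached from $y$ along uncovered directed edges. Since $h$
increases along these, $x\notin Y$. If $Y$ did not meet $\partial P$, lowering $h$
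by $4$ on $Y$ would give a tiling that covers $xy$. So $Y$ meets $\partial P$, and
the same holds going backwards from $x$. Hence $xy$ lies on a directed crosscut
along which $h$ increases by $1$ at each step. This is the largest possible
increase, so no tiling covers an edge of the crosscut. Cut along it and repeat.

The steps of such a crosscut are alternately horizontal and vertical, so $h_*$
gains at most $2-c$ in two steps. By (\ref{tame}), $h-h_*-u$ increases at a linear
rate as long as $d\ge L$. It is $O(L)$ wherever $d\le L$. So the crosscut stays
within $O(1)$ of $\partial P$.
\end{proof}

The pieces are tiled independently, each has tame boundary values with a larger
$M$, and one of them converges to $U$. The variance bound (\ref{var}) below holds
in every piece, so we may assume that there is only one. The adjacency graph of
the squares of $P$ is then an elementary bipartite graph. Such a graph, if it is
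not a single edge, is $2$-connected, and it still has a perfect matching after one
black and one white vertex are removed \cite[chapter 4]{LP}.

Identify squares with their centers. Let $\eta=1$ on the squares in even rows and
$\eta=i$ on those in odd rows. For adjacent black $b$ and white $w$ put
$$K(b,w)=\eta_b\eta_w(w-b)\in\{\pm1\}.$$
The product of the four entries around a vertex is negative. We multiply the
entries by generic factors in $[1,1+e^{-N^3}]$ and weight the tilings accordingly.
This changes their law negligibly. Let $K^{-1}$ be the inverse of the restriction
of $K$ to adjacencies in $P$. By the matching property above, {\it no entry of
$K^{-1}$ is zero}.

We write $e=(b,w)$ for the edge between $b$ and $w$, and $1_e$ for the indicator
that it is covered. By \cite{K97} the $1_e$ form a determinantal process with
kernel $\Pi(e,e')=K(b,w)K^{-1}(w',b)$. In particular, for $e\ne e'$,
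\begin{equation}\label{edgecov}
\Cov(1_e,1_{e'})=-K(b,w)K(b',w')K^{-1}(w,b')K^{-1}(w',b).
\end{equation}
For a directed edge let $\sigma_e=1$ if its white square is on the left and
$\sigma_e=-1$ otherwise. The increment of $h$ along $e$ is
$\sigma_e(1-4\cdot1_e)$.

\subsection{Frames}
Let $\Gamma$ be a complex function on white squares. For a black square $b$ with
neighbors $w_1,\dots,w_4$ in counterclockwise order, put
$\gamma_j=K(b,w_j)\Gamma(w_j)$. We call $\Gamma$ a {\bf frame} if all the quotients
$\gamma_{j+1}/\gamma_j$ lie in a fixed compact subset of $\H$. It is {\bf exact} if
$K\Gamma=0$, that is, $\sum\gamma_j=0$.

The {\bf ratio} to $\Gamma$ of a real function $G$ on white squares is the complex
function $g$ on vertices such that
$$G(w)=\Re\bigl(g(x)\Gamma(w)\bigr)\quad\mbox{for both white squares $w$ at $x$.}$$
Thus $|g(x)|\asymp\max_w|G(w)/\Gamma(w)|$. We extend $g$ bilinearly to each
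square. It maps every white square into a line. All definitions and results have
counterparts with the colors exchanged.

\begin{lemma}\label{quad}
If $K\Gamma(b)=KG(b)=0$, then on $b$ the map $g$ is either constant or a
diffeomorphism onto a convex quadrilateral, with $\Jac g\ge c|\nabla g|^2$. The
quadrilateral has comparable sides and angles bounded away from $0$ and $\pi$. If
the numbers $v_j=K(b,w_j)G(w_j)$ are nonzero and do not alternate in sign, then
$g\neq0$ on $b$. Without the first assumption,
$$\int_b|\nabla g|^2\le C\int_b\Jac g+
C|\gamma_1|^{-2}\Bigl(|KG(b)|^2+|K\Gamma(b)|^2\max_b|g|^2\Bigr).$$
\end{lemma}
\begin{proof}
Scale so that $|\gamma_1|=1$. Let $g_j$ be the value at the corner between $w_j$
and $w_{j+1}$, and let $s_j=\Im(\bar\gamma_j\gamma_{j+1})\asymp1$. Then
$g_j-g_{j-1}=i\bar\gamma_jt_j$ with $t_j$ real. Expressing all four $v_k$ through
$g_j$ gives
$$s_{j-1}t_j+s_{j+1}t_{j+1}=\Re\bigl(g_jK\Gamma(b)\bigr)-KG(b).$$
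The Jacobian is affine on $b$ and equals $-t_jt_{j+1}s_j$ at the $j$th corner.
This gives the last inequality. When the right side vanishes, the $t_j$ are
comparable and alternate in sign, which gives the first assertions. The origin
lies in the quadrilateral only if $t_jv_j\ge0$ for all $j$, and then the $v_j$
alternate.
\end{proof}

\begin{lemma}\label{wkb}
On a neighborhood of $NV_0$ there are exact frames on the white and black squares,
$$\Gamma=\bar\eta Ae^{S}(1+O(\eps)),\qquad \Lambda=\bar\eta Ae^{-S}(1+O(\eps)).$$
Moreover, for any function $E$ on the black squares of this neighborhood, the
equation $KY=E$ has a solution with $\|e^{-S}Y\|_2\le CN\|e^{-S}E\|_2$.
\end{lemma}
\begin{proof}
For a smooth amplitude $a$, Taylor's formula and (\ref{burgers}) give
$$K(\bar\eta ae^S)=\eta e^S\bigl(\eps(2Da+a\operatorname{div}D)+O(\eps^2)\bigr),$$
with derivatives in the unscaled variable. For $e^{-S}$ and $K^T$ the first-order
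term has the opposite sign. Since $\operatorname{div}(A^2D)=0$, this term vanishes
for $a=A$. Taking $a=A+\eps A_1$, where $A_1/A$ solves a $\dbar$-equation on $V$,
we cancel the next term too. We get $\Gamma_0$ and $\Lambda_0$ that solve the
equations with relative error $O(\eps^3)$. They are frames, because their
quotients are close to $ie^{\pm p\pm q}$.

Let $F$ be a real function supported on the black squares of the neighborhood, and
let $f$ be its ratio to $\Lambda_0$. We have $\int\Jac f=0$, and the Jacobian
vanishes on black squares. Every edge borders a white square, so Lemma~\ref{quad}
gives
$$\|\nabla f\|_2\le C\|e^SK^TF\|_2+C\eps^3\|f\|_2 .$$
With Poincar\'e's inequality $\|f\|_2\le CN\|\nabla f\|_2$ we obtain
$\|e^SF\|_2\le CN\|e^SK^TF\|_2$. The last assertion follows by duality. Applied to
$E=-K\Gamma_0$, it corrects $\Gamma_0$ with relative error $O(\eps)$. The same
works for $\Lambda_0$.
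\end{proof}

Unless stated otherwise, ratios are taken to these $\Gamma$ and $\Lambda$. Direct
substitution gives two facts about a directed edge $e=(b,w)$ in the $j$th
coordinate direction.
\begin{enumerate}
\item[(A1)] The average of $\sigma_eK(b,w)\Lambda(b)\Gamma(w)$ over two
consecutive such edges is $i\partial_jZ+O(\eps)$.
\item[(A2)] Translating $e$ by $1+i$ multiplies
$\sigma_eK(b,w)\Lambda(b)\overline{\Gamma(w)}$ by $-e^{-2i\Im(p+q)}+O(\eps)$. By
(\ref{burgers}) this is bounded away from $1$.
\end{enumerate}
So when summed over a region against a slowly varying function, the first quantity
can be replaced by $i\,dZ$, and the second by $0$ after a summation by parts.

Similarly, let $\chi$ be smooth with compact support. Since $K^T\Lambda=0$,
$$\sum_b\chi(b)\Lambda(b)KG(b)=\sum_wG(w)\sum_bK(b,w)\Lambda(b)(\chi(b)-\chi(w)).$$
The inner sum is $-2\eta Ae^{-S}D\chi$ to leading order. Write
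$2G=g\Gamma+\bar g\bar\Gamma$; the second term oscillates as in (A2). Hence
\begin{equation}\label{weak}
\sum_b\chi\Lambda\,KG=-\int g\,\dbar\chi+
O\Bigl(\int|\nabla g||\nabla\chi|+|g|\,(\eps|\nabla\chi|+|\nabla^2\chi|)\Bigr).
\end{equation}
The main integral uses the area element of $Z$, and the terms in the error are
maximized over neighborhoods of bounded size.

\begin{lemma}\label{smooth}
There is $\alpha_0\in(0,\frac12)$, depending only on $h_*$ and $V_0$, such that
the following holds. Let $KG=0$ and $|g|\le1$ on a ball $B(x,R)\subset P$. Then on
$B(x,R/4)$ we have $|g(y)-g(y')|\le C(|y-y'|/R)^{\alpha_0}$, and there is a smooth
$g^*$ with $|g-g^*|\le CR^{-\alpha_0}$ and $|\dbar g^*|\le CR^{-1-\alpha_0}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{quad}, $\Jac g\ge0$, and the energy $\int|\nabla g|^2$ on a square
is at most $C$ times the integral of $\Jac g$ over the nearby squares. For a
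cutoff $\chi$ and a constant $a$, Stokes' theorem gives
$$\int\chi^2\Jac g\le C\int\chi|\nabla\chi||g-a||\nabla g|.$$
With $a=0$ this bounds the energy in $B(x,R/2)$ by $C$. With $a$ the mean of $g$
on an annulus, and Poincar\'e's inequality, it bounds the energy in a ball by $C$
times the energy in the surrounding annulus. So the energy decays like a power of
the radius, and Morrey's lemma gives the H\"older estimate with some exponent
$\alpha_1\le\frac12$. Let $g^*$ be the mollification of $g$, in the coordinate
$Z$, at scale $R^{1-\alpha_1/2}$. By (\ref{weak}),
$\dbar g^*=O(R^{-1-\alpha_1/2})$. Take $\alpha_0=\alpha_1^2/2$.
\end{proof}

\subsection{The coupling function}
Put $G_b=K^{-1}(\cdot,b)$ and $F_w=K^{-1}(w,\cdot)$, and let $g_b$, $f_w$ be their
ratios. We call $b$ and $w$ their {\bf sources}. Fix squares $b_0$ and $w_0$ that
each have an edge on $\partial P$, and abbreviate the corresponding functions to
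$G_0,g_0,F_0,f_0$. Let $\xi:P\to\H$ be conformal. We normalize it to send the
midpoint of that edge of $w_0$ to $\infty$, and $N$ times a fixed point of $U$ to
$i$. Put
$$\lambda=f_0\Lambda,\qquad \mu=\xi'\,\Gamma/f_0,\qquad \kappa=|f_0e^{-S}|,$$
where $f_0$ is evaluated at any corner of the square. Write $z^+=z$, $z^-=\bar z$
and ${\cal C}(x,y)=\Cov(h(x),h(y))$.

\begin{prop}\label{coupling}
Assume (\ref{tame}) with $\beta$ small enough.

{\rm(a)} For neighbors $x,x'$ we have $f_0(x')/f_0(x)\to1$ as $d(x)\to\infty$. For
each $\rho_0$ there are $L,C$ such that, if $d(b)\ge L$ and $\rho(w,b)\le\rho_0$,
$$|K^{-1}(w,b)|\le\frac{C\,\kappa(b)}{\kappa(w)\,|w-b|}.$$

{\rm(b)} Uniformly for $(\eps w,\eps b)$ in compact subsets of $U\times U$ off the
diagonal,
$$K^{-1}(w,b)=\frac1{2\pi}\sum_{s,t\in\{\pm\}}
\frac{\mu^s(w)\lambda^t(b)}{\xi^s(w)-\xi^t(b)}+o(|\mu(w)\lambda(b)|).$$

{\rm(c)} If $d(x),d(y)\ge L$ and $\rho(x,y)\ge5$, then
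$$|{\cal C}(x,y)|\le C\,d(x)d(y)\sum|K^{-1}(w,b')K^{-1}(w',b)|\le C',$$
where the sum is over the squares $w',b'$ at $x$ and $w,b$ at $y$.
\end{prop}

The proof is in section~\ref{propproof}. Parts (a) and (c) do not use the
convergence of $\eps P_\eps$.

\section{Proof of Theorem \protect\ref{main}}
We first show that
\begin{equation}\label{logbound}
|{\cal C}(x,y)|\le C\log\frac{CN}{1+|x-y|}\qquad\mbox{when }d(x),d(y)\ge L.
\end{equation}
For $\rho(x,y)\ge5$ this follows from Proposition~\ref{coupling}(c). Otherwise move
$x$ and $y$ apart along the geodesic through them, each by hyperbolic distance $6$,
to $x'$ and $y'$. By (\ref{edgecov}) and part (a), two edges on these paths have
covariance $O((1+|e-e'|)^{-2})$. Summing, the covariance of $h(x)-h(x')$ and
$h(y)-h(y')$ obeys (\ref{logbound}). The other three terms are bounded by part (c).

Where $d\le L$ we have $|h-\E h|\le C$. Hence, if $\phi(\eps\,\cdot)$ is nonzero at
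$n$ interior vertices,
\begin{equation}\label{var}
\operatorname{Var}X_\eps(\phi)\le C\eps^2n\,\|\phi\|_\infty^2 .
\end{equation}
So it is enough to treat smooth $\phi$ with compact support in $U$. Pass to a
subsequence along which $\xi(N\,\cdot)$ converges to a conformal map $U\to\H$,
which we also call $\xi$.

Next we find the covariance. Let ${\cal C}_\infty$ be a subsequential weak limit of
${\cal C}(Nx,Ny)$. Insert part (b) in (\ref{edgecov}). Each edge carries a factor
$\sigma_eK(b,w)\mu^s(w)\lambda^t(b)$. By (A1) and (A2), this averages to
$is\,d\xi^s$ when $s=t$ and to $0$ when $s\neq t$. So, off the diagonal,
$$d_xd_y\,{\cal C}_\infty=-\frac4{\pi^2}\sum_{s,t}
\frac{st\,d\xi^s(x)\,d\xi^t(y)}{(\xi^s(x)-\xi^t(y))^2}
=\frac{16}\pi\,d_xd_y\,{\cal G}.$$
Thus ${\cal C}_\infty-\frac{16}\pi{\cal G}$ is a function of $x$ plus a function of
$y$. By parts (b) and (c), for $\rho(x,y)>5$,
$$|{\cal C}_\infty(x,y)|\le C\,\frac{\Im\xi(x)\,\Im\xi(y)}{|\xi(x)-\xi(y)|^2},$$
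which tends to $0$ as either point tends to $\partial U$. Therefore
${\cal C}_\infty=\frac{16}\pi{\cal G}$. With (\ref{logbound}) this gives
\begin{equation}\label{varlimit}
\operatorname{Var}X_\eps(\phi)\to\frac{16}\pi\iint\phi(x)\phi(y){\cal G}(x,y).
\end{equation}

Suppose now that $\int\phi=0$, so that $\phi=\operatorname{div}v$ for a smooth
vector field $v$ with compact support in $U$. After a summation by parts,
$X_\eps(\phi)$ equals $\sum_ea_e(1_e-\E1_e)$, up to an error that is negligible by
(\ref{var}). Here $a_e=4\eps\sigma_ev_j(\eps x)$ for the edge from $x$ in the $j$th
direction. The Laplace transform of $\sum a_e1_e$ is $\det(1+(e^{ta}-1)\Pi)$. So its
$n$th cumulant is a linear combination of the traces
$$\operatorname{Tr}(a^{n_1}\Pi\cdots a^{n_k}\Pi),\qquad n_1+\dots+n_k=n.$$

Let $n\ge3$. In the bound of part (a) the factors $\kappa$ cancel around a cycle.
So such a trace is at most
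$C\eps^n\sum\prod_{j=1}^k(1+|e_j-e_{j+1}|)^{-1}$, with indices modulo $k$. This
tends to $0$ for $k<n$. For $k=n$ the function $\prod|x_j-x_{j+1}|^{-1}$ is locally
integrable, so the terms near the diagonals are uniformly small. By part (b) and
the same averaging as before, the trace tends to a constant times
$$\sum_{s_1,\dots,s_n}\int_{U^n}\prod_{j=1}^n
\frac{s_j\,(v\cdot\nabla\xi^{s_j})(x_j)}{y_j-y_{j+1}},\qquad y_j=\xi^{s_j}(x_j).$$
This is zero, because the sum of $\prod(y_j-y_{j+1})^{-1}$ over all cyclic
orderings vanishes. Indeed, inserting $y_n$ between $y_k$ and $y_l$ in a cycle on
the other points multiplies the product by
$(y_k-y_n)^{-1}-(y_l-y_n)^{-1}$, and these terms telescope. So all cumulants of
order at least $3$ tend to $0$, and $X_\eps(\phi)$ is asymptotically Gaussian.

For general $\phi$, choose a smooth probability density $\nu$ with compact support
such that $\iint\nu\nu\,{\cal G}$ is as small as we like. One can spread $\nu$ over
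a thin annulus near the boundary, in a uniformization by the disc. Then
$\phi-\nu\int\phi$ has integral zero, and $X_\eps(\nu)$ is small by
(\ref{varlimit}). The theorem follows.

\section{Proof of Proposition \protect\ref{coupling}}\label{propproof}
We state the results for the functions $G_b$. They also hold for the $F_w$.

\subsection{Signs}\label{signs}
At a black square $b'$, consider the cyclic sequence of the numbers
$K(b',w)G_b(w)$, as $w$ runs over its neighbors in $P$. Each {\bf sign change} in
this sequence lies either at a corner of $b'$ that is an interior vertex, or on the
outer face of the adjacency graph. The outer face is bounded by a simple cycle.

\begin{lemma}\label{euler}
There is no sign change at $b$, and there are exactly two at every other black
square. Every black square on the outer cycle but one has a sign change on the
outer face.
\end{lemma}
\begin{proof}
Let there be $B$ black squares, $n$ of them on the outer cycle, and let $n_0$ of
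these have no sign change on the outer face. By Euler's formula there are $2B-n-1$
interior vertices. The product of $K$ around each of them is negative, so exactly
one of its two black squares has a sign change there. The total number of sign
changes is therefore $2B-1-n_0$. This number is even. Each $b'\ne b$ has at least
two, since its numbers are nonzero and add up to $0$. Hence $n_0=1$, and the rest
follows.
\end{proof}

By Lemma~\ref{quad}, $g_b$ has no zeros outside the square $b$. Let
$\psi_b=\arg g_b$. It changes by less than $\pi$ on each such square or edge.

We can compute $\psi_b$ from the signs. Define $\theta_b$ and $\Theta$ on white
squares by their increments from $w_j$ to $w_{j+1}$, across an interior corner of a
black square. The increment of $\theta_b$ is $\pi/2$ if there is a sign change and
$-\pi/2$ if not. That of $\Theta$ is $\arg(\gamma_{j+1}/\gamma_j)-\pi/2$. The two
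black squares at a vertex give consistent values. By Lemma~\ref{euler}, the only
monodromy of $\theta_b$ is $-2\pi$ around $b$. The increments of $\theta_b-\Theta$
lie in $(-\pi,\pi)$ and agree modulo $2\pi$ with those of $\arg(G_b/\Gamma)$. On a
white square, $\psi_b$ is within $\pi/2$ of $\arg(G_b/\Gamma)$. So, with suitable
additive constants,
\begin{equation}\label{psitheta}
|\psi_b-(\theta_b-\Theta)|<\pi/2 .
\end{equation}
This holds for every exact frame, and $\theta_b$ does not depend on the frame. For
our $\Gamma$ we have $\Theta=\Im S+O(1)$, and for $\Lambda$ we have
$\Theta=-\Im S+O(1)$.

Follow the outer cycle counterclockwise, for at most one turn. At a square with $k$
interior corners it turns left by $(2-k)\pi/2$, and this square has $3-k$ edges on
$\partial P$. Let $T_B$ and $T_W$ be the accumulated turning at black and at white
squares. The winding of the boundary is $W=T_B+T_W$, and
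$h=\frac2\pi(T_W-T_B)+O(1)$. All black squares on the cycle, with at most two
exceptions, have exactly one interior sign change. Passing one of them changes
$\theta_b$ by $(k-2)\pi/2$. So, along the boundary and up to an additive constant,
\begin{equation}\label{bdry}
\theta_b=-T_B+O(1)=-\tfrac12W+\tfrac\pi4h+O(1).
\end{equation}
For $F_w$ the term $\frac\pi4h$ has the opposite sign.

Let $\Xi$ be the argument of the derivative of a conformal map from $P$ onto the
disc. It is harmonic, and $|\nabla\Xi|\le C/d$ by Koebe's theorem. Reflecting in a
boundary edge and using Koebe's theorem again, we see that $\Xi=-W+O(1)$ at the
squares along $\partial P$, up to an additive constant. In particular $W$ is tame.
Put $\psi_0=\arg g_0$ and $\tilde\psi_0=\arg f_0$, which are single-valued. Next to
the boundary, and again up to additive constants,
\begin{equation}\label{bdry2}
\psi_0=\tfrac12\Xi+\tfrac\pi4u+O(1),\qquad
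\tilde\psi_0=\tfrac12\Xi-\tfrac\pi4u+O(1).
\end{equation}

\subsection{Length and area}
Let $g$ be the ratio of $G_b$ to an exact frame, on a union $\Omega$ of squares
that have only interior corners and do not include $b$. For almost every $s$ the
set $\{\log|g|=s\}$ consists of curves that avoid the vertices. We call them
{\bf level curves}. By Lemma~\ref{quad} they can be oriented so that
$\psi=\arg g$ increases strictly in black squares and is constant in white squares.
No level curve lies in a single white square.

Suppose that $\psi$ is single-valued. Then no level curve is closed. In the same
way $|g|$ is monotone along generic level lines of $\psi$, so these are not closed
either. Hence $\psi$ satisfies the maximum and minimum principles.

\begin{lemma}\label{area}
There are $c,C$, depending only on the compact set in the definition of a frame,
such that the following holds for $1\le m\le cR$ and $16\le J\le R$.

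{\rm(i)} If $B(x,R)\subset\Omega$, and $\psi$ increases by at most $m$ along every
arc of a level curve in $B(x,R)$, then
$$\osc_{B(x,R/2)}\log|g|\le Cm,\qquad \osc_{B(x,R/J)}\psi\le Cm/\sqrt{\log J}.$$

{\rm(ii)} Let $x\in\Omega$, $R=Jd(x)$, and $\varphi=\pm\psi+\mbox{\rm const}$. If
$\varphi\le m$ on $\Omega\cap B(x,R)$ and $\varphi\le0$ on
$\partial\Omega\cap B(x,R)$, then $\varphi(x)\le\pi+Cm/\sqrt{\log J}$.
\end{lemma}
\begin{proof}
For each $s$, take $n(s)$ disjoint arcs of level $s$ in $B(x,R)$, each of diameter
at least $R/4$ and each with an increase of $\psi$ at most $m$. We claim that
\begin{equation}\label{flux}
\int n(s)\,ds\le Cm .
\end{equation}
Each arc passes through at least $c_1R$ black squares. Put $t=2m/(c_1R)$, which is
small. At least half of these passages are {\it short}, meaning that $\psi$
increases by at most $t$.

The image of a short passage is an arc of the circle of radius $e^s$, of angle at
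most $t$, with its ends on the boundary of the quadrilateral. If the ends are on
different sides, then by the shape of the quadrilateral one of its vertices is
within $Cte^s$ of them. If they are on the same side, the distance from $0$ to the
line of that side is $e^s(1-O(t^2))$. So a given square has short passages only for
a set of $s$ of measure $O(t)$, and at most four for each $s$. Therefore
$R\int n(s)\,ds\le CtR^2$, which is (\ref{flux}).

In case (i), every level arc that meets $B(x,R/2)$ continues to
$\partial B(x,R)$. So (\ref{flux}) bounds the oscillation of $\log|g|$. It also
shows that the image of $B(x,R/2)$ under $\log g$ has area at most $Cm^2$, counted
with multiplicity.

A quadrilateral as in Lemma~\ref{quad} contains a disc of radius comparable to its
diameter. So if it avoids $0$, the area of its logarithm is at least $c$ times the
square of the oscillation of $\psi$ on it. Every edge borders a black square.
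Therefore the sum over the edges in $B(x,R/2-2)$ of the squared oscillation of
$\psi$ is at most $Cm^2$. By the Cauchy--Schwarz inequality, there is a square
lattice contour around $x$, of radius between $R/J$ and $R/4$, on which $\psi$
oscillates by at most $Cm/\sqrt{\log J}$. The maximum principle finishes the proof
of (i).

In case (ii), start from a point of $\Omega\cap B(x,R/2)$ with $\varphi>0$, and
follow its level curve in the direction in which $\varphi$ increases. It cannot hit
$\partial\Omega$ before it reaches $\partial B(x,R)$. So the part of
$\Omega\cap B(x,R/2)$ where $\varphi>0$ has image of area at most $Cm^2$. Hence the
same bound on squared oscillations holds for $(\varphi-\pi)_+$, extended by zero
outside $\Omega$. Choose a contour as before, of radius at least $2d(x)$. It
surrounds a point of $\partial P$, so it is not contained in $\Omega$. Therefore
$(\varphi-\pi)_+\le Cm/\sqrt{\log J}$ on it, and we conclude by the maximum
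principle.
\end{proof}

\subsection{Regularity away from the boundary}
\begin{lemma}\label{reg}
If $\beta$ is small enough, there is $\alpha>0$ such that the following holds for
all $b$ and $w$. Put $\delta=\delta(x)=\min(d(x),|x-b|)$.

{\rm(i)} The oscillation of $\psi_b$ on $B(x,\delta/2)$ is at most $Cd(x)^\beta$.

{\rm(ii)} Where $\delta\ge L$, we have $g_b(x')/g_b(x)=1+O(\delta^{-\alpha})$ for
$|x'-x|\le\delta^{1/2}$. Also $\log g_b$ differs by $O(\delta^{-\alpha})$ from a
smooth function whose $\dbar$-derivative is $O(\delta^{-1-\alpha})$.

{\rm(iii)} If $\delta'=\min(\delta,|x-w|)\ge L$, then $\log(f_wg_b)$ has bounded
oscillation on $B(x,\delta'/2)$.
\end{lemma}

By the Cauchy--Pompeiu formula, (ii) shows that on $B(x,\delta/2)$ the function
$\log g_b$ is within $O(\delta^{-\alpha})$ of a holomorphic function.

\medskip
\begin{proof}
{\it Step 1: (i) for $b=b_0$.} Let $\Psi=\frac12\Xi+\frac\pi4u$, which satisfies a
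bound of the form (\ref{tame}). Going straight to the boundary and using
(\ref{bdry2}), we get
$$|\psi_0-\Psi|\le C_0d+Cd^\beta,$$
with $C_0$ an absolute constant. Let $a$ be the maximum of
$|\psi_0-\Psi|/d^\beta$ over the interior vertices. It suffices to bound $a$. Let
it be attained at $x$, and write $d=d(x)$. We may assume that $a$ and $d$ are
large. Then $ad^\beta\le2C_0d$.

Choose $J$ so large that $4C_0/J\le c$ and $C/\sqrt{\log J}\le\frac18$, with the
constants of Lemma~\ref{area}. Require that $(2J)^\beta\le2$, and choose $\tau>0$
with $(2\tau)^\beta\le\frac14$. Put $R=Jd$. Consider the squares that meet $B(x,R)$
and are at distance at least $\tau d$ from $\partial P$, and let $\Omega$ be the
component of their union that contains $x$. It is covered by boundedly many balls
of radius $\tau d/2$, so $\Psi$ oscillates on it by at most $C'd^\beta$, where $C'$
does not depend on $a$.

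Points of $\Omega\cap B(x,R)$ are within $2Jd$ of $\partial P$, and points of
$\partial\Omega\cap B(x,R)$ are within $2\tau d$. So, after increasing $C'$,
Lemma~\ref{area}(ii) applies to
$$\varphi=\pm(\psi_0-\Psi(x))-\tfrac14ad^\beta-C'd^\beta,\qquad m=2ad^\beta\le cR .$$
It gives $\frac34ad^\beta-C'd^\beta\le\pi+\frac14ad^\beta$. Hence $a\le C$.

{\it Step 2: (ii) for $b=b_0$.} By Lemma~\ref{area}(i), dividing the radius by $J$
at least halves the oscillation of $\psi_0$, until that oscillation is bounded. So
$\psi_0$ has bounded oscillation on balls of radius
$R=d^{1-\beta\log_2J}$. By the same lemma, so does $\log|g_0|$. Apply
Lemma~\ref{smooth} to $g_0/g_0(x)$ on such balls, and glue the logarithms of the
smoothed functions with a partition of unity. The errors are $O(R^{-\alpha_0})$ in
$\log g_0$ and $O(R^{-1-\alpha_0})$ in its $\dbar$-derivative. If
$\beta\log_2J\le\alpha_0/4$, we get (ii) with $\alpha=\alpha_0/4$. This is the last
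condition on $\beta$; none of the conditions involves $M$.

{\it Step 3: general $b$.} We show that
\begin{equation}\label{compare}
\osc_{B(x,\delta/2)}(\psi_b-\psi_0)\le C .
\end{equation}
This gives (i). It also gives (ii), by the argument of Step 2 on balls of radius
$\delta^{1-\beta\log_2J}$.

Let $Q$ be a component of the union of the squares at distance at least $L$ from
$\partial P$. Put $G'(w)=\eta_w^2G_0(w+1+i)$. For unit weights, $G'$ solves $KG'=0$
on $Q$. With our weights there is an error of relative size $O(e^{-N^3})$. By Step
2, $|g_0\Gamma|$ varies on $Q$ by a factor of at most $e^{CN^2}$. So we can remove
the error with Lemma~\ref{wkb}, at negligible cost.

Let $\Gamma'=G_0+iG'$. By Step 2, near a given vertex $\Gamma'$ equals
$T(g_0\Gamma)$ up to a small relative error, where
$$T(z)=\Re z+i\Re(-ie^{p+q}z).$$
This real-linear map has determinant $\Re e^{p+q}\ge c$. So $\Gamma'$ is an exact
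frame on $Q$. The ratio of $G_0$ to $\Gamma'$ is $1$. Let $g'$ be the ratio of
$G_b$ to $\Gamma'$. By (\ref{psitheta}),
$$\arg g'=\theta_b-\theta_0+O(1)=\psi_b-\psi_0+O(1).$$

We claim that $\arg g'$ increases by $O(1)$ along every level curve of $g'$ in
$Q\setminus b$. At most eight ends of curves of a given level lie on the boundary
of the square $b$. Join them in pairs along the parts of that boundary where $|g'|$
exceeds the level. The argument varies by at most $4\pi$ on these parts. We obtain
simple loops, along which the net increase is at most $2\pi$, and simple arcs with
both ends on $\partial Q$. Such an arc can be prolonged to $\partial P$, outside
$Q$, by two paths of length $O(L)$. The result is a simple loop or a crosscut, up
to pieces of length $O(L)$. In $P\setminus b$ a crosscut is homotopic to an arc of
$\partial P$, and there $\theta_b-\theta_0$ changes by $O(1)$, by (\ref{bdry}).
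This proves the claim.

Lemma~\ref{area}(i), with $m=O(1)$ and a bounded number of balls, now gives
(\ref{compare}) for large $\delta$. For bounded $\delta$ it is trivial.

{\it Step 4: (iii).} Let $v=\psi_0+\tilde\psi_0-\Xi$. By (\ref{bdry2}) it is
bounded where $d\le L$. Elsewhere, by (ii), its mean over a $Z$-circle of radius
$cd$ differs from its value at the center by $O(d^{-\alpha})$. Let $r\asymp d$ be
the conformal radius. Since $\Delta\log r=-4/r^2$, we have
$\Delta r^{-\alpha}\ge4\alpha r^{-\alpha-2}$. So for $C$ large,
$\pm v+Cr^{-\alpha}$ has no maximum where $d>L$. Hence $v$ is bounded.

With (\ref{compare}) and Koebe's theorem, this bounds the oscillation of
$\arg(f_wg_b)$ on the balls in (iii). On these balls $\log(f_wg_b)$ is within
$O(1)$ of a holomorphic function. So the Borel--Carath\'eodory inequality bounds
the oscillation of its real part on smaller balls, and (iii) follows by chaining.
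\end{proof}

\subsection{Reaching the boundary}
The next lemma takes the place of a boundary condition.

\begin{lemma}\label{path}
Let $\zeta:P\to\H$ be conformal, with $\zeta(y)=i$ at a vertex $y$ such that
$d(y)\ge L$. Let $(F_j,G_j)$ be at most four pairs of the form $(F_w,G_b)$, with
ratios $(f_j,g_j)$, whose sources do not meet $\{|\zeta|\le4\}$. Then there is a
lattice path $\gamma$ from $y$ to $\partial P$, bordered by squares in
$\{|\zeta|<4\}$, such that for each $j$
$$\sum_{(b,w)\in\gamma}|F_j(b)G_j(w)|\le C\,d(y)\,|f_jg_j|(y).$$
\end{lemma}
\begin{proof}
Put $\ell_j=\log|f_jg_j/\zeta'|$, so that $d\,|f_jg_j|\asymp e^{\ell_j}\Im\zeta$.
We fix a small $\tau$ and then a large $L_1$. We construct points
$y_0=y,y_1,\dots$ with $\Im\zeta(y_k)=\tau^k$, such that each of the quantities
$e^{\ell_j}\Im\zeta$ is at least halved at each step. We stop as soon as
$d(y_k)<L_1$.

Suppose that $\zeta(y_k)=a+i\tau^k$, and consider the rectangle
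$$[a-\tau^k,a+\tau^k]\times[\tau^{k+1},2\tau^k].$$
It lies in $\{|\zeta|<3\}$. If $L_1$ is large in terms of $\tau$, then by
Lemma~\ref{reg}(ii) and (iii) each $\ell_j$ is within $O(1)$, on the rectangle, of
a harmonic function with gradient $O(1/\Im\zeta)$. These constants do not depend on
$\tau$.

Run Brownian motion from $\zeta(y_k)$ until it leaves the rectangle. By It\^o's
formula for $\log\Im\zeta$, the expected integral of $(\Im\zeta)^{-2}$ is at most
$2\log(1/\tau)$. So the increment of each $\ell_j$ has second moment
$O(\log(1/\tau))$. The motion leaves through the bottom side with probability at
least $c$. By Chebyshev's inequality, there is a point on that side at which no
$\ell_j$ has increased by more than $C\sqrt{\log(1/\tau)}$. For small $\tau$ this is
less than $\log(1/2\tau)$, and we take this point as $y_{k+1}$.

By Lemma~\ref{reg}(iii), a lattice path that follows the geodesic from $y_k$ to
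$y_{k+1}$ contributes $O(d(y_k)|f_jg_j|(y_k))$. These contributions decrease
geometrically. At the last point $y_*$ the distance $d(y_*)$ is less than $L_1$,
but comparable to it. It remains to join $y_*$ to $\partial P$ at a cost
$O(|f_jg_j|(y_*))$. The constant may now depend on $L_1$.

Let {\it layer $n$} consist of the squares at $\ell^1$-distance $n$ from a square at
$y_*$. It has four tips and four sides of $n-1$ squares each. Let $\Delta_n$ be the
closed union of the layers up to $n$, and let $n_*$ be the largest $n$ with
$\Delta_n\subset P$. If $L$ is large in terms of $L_1$, Beurling's estimate shows
that all the squares used below lie in $\{|\zeta|<4\}$. In particular none is a
source.

We claim that $|G_j|\le C|g_j\Gamma|(y_*)$ on $\Delta_{n_*+1}$ and on the sides of
layer $n_*+2$, and likewise for $F_j$. For layers up to $d(y_*)/4$ this follows
from Lemma~\ref{reg}(ii). Suppose that it holds on $\Delta_n$, where
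$n\le n_*+1$, and that layer $n+1$ is white. Let $w_1,\dots,w_n$ be one of its
sides. Between $w_k$ and $w_{k+1}$ is a black square $b$ of layer $n$, whose three
inner corners are interior vertices and whose other two neighbors are in layer
$n-1$. The equation at $b$ bounds
$$K(b,w_k)G_j(w_k)+K(b,w_{k+1})G_j(w_{k+1}).$$
So if one of the $G_j(w_k)$ were very large, all would be, and each of these black
squares would have a sign change at its outer corner. By Lemma~\ref{euler} there
would be exactly one more, at an inner corner. Then $\theta-\Theta$ would change
from $w_k$ to $w_{k+1}$ by $\pi$ minus an angle $\arg(\gamma_{l+1}/\gamma_l)$,
always in the same direction. The total change would be at least $cn$. But
Lemma~\ref{reg}(i), applied along the segments from $w_1$ and $w_n$ to the center,
bounds it by $Cn^\beta\log n$. This is a contradiction when $L_1$ is large.

So the sides of layer $n+1$ obey the bound. If $n\le n_*$, the equations at the
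tips of layer $n$ then bound the tips of layer $n+1$. This proves the claim.

Finally, some vertex of $\Delta_{n_*+1}$ lies on $\partial P$. It can be joined to
$y_*$ by $O(L_1)$ edges that are bordered by squares covered by the claim.
\end{proof}

\subsection{Conclusion}
For a pair $(F,G)=(F_{w'},G_{b'})$, let $H$ be the function on vertices whose
increment along $e=(b,w)$ is $\sigma_eK(b,w)F(b)G(w)$, and is zero along boundary
edges. It has monodromy $\pm K^{-1}(w',b')$, with opposite signs, around the two
sources, and none around other squares. We need two properties of $H$.

First, $H$ has no local extremum at an interior vertex $x$. Indeed, one of the two
white squares at $x$ has no sign change of $F$ there. The two increments of $H$
through $x$ along this square have the same sign.

Second, suppose that on a large ball $fg$ converges after rescaling to a
holomorphic function. Then by (A1) and (A2) the rescaled $H$ converges, up to a
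constant, to
\begin{equation}\label{Hlimit}
-\tfrac12\Im\int fg\,dZ .
\end{equation}

\medskip
\noindent{\it Proof of {\rm(a)}.} The first assertion is part of
Lemma~\ref{reg}(ii). Let $d(b)$ be large. Since $\arg g_b$ has monodromy $-2\pi$,
the function
$${\cal L}=\log\bigl(f_0g_b\cdot(Z-Z(b))\bigr)$$
is single-valued. By Lemma~\ref{reg}(ii) and the Cauchy--Pompeiu formula, its means
over the $Z$-circles around $b$ with radii $t<t'$ in $[L,cd(b)]$ differ by
$O(t^{-\alpha})$. Let $\log c_b$ be the mean over the largest circle. By
Lemma~\ref{reg}(iii),
\begin{equation}\label{pole}
{\cal L}(x)=\log c_b+O(1)\qquad\mbox{for }|x-b|\ge L,\quad\rho(x,b)\le\rho_0 .
\end{equation}

Let $d(b)\to\infty$ and rescale by $d(b)^{1/3}$ around $b$. Any limit of
${\cal L}-\log c_b$ is a bounded holomorphic function on $\C\setminus\{0\}$ with
mean zero on circles, so it vanishes. On this scale $f_0=f_0(b)(1+o(1))$. Apply
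(\ref{weak}) to $G_b$, with $\chi$ a cutoff at this scale that equals $1$ near $b$.
The left side is $\Lambda(b)$, and we get
\begin{equation}\label{residue}
c_b=\lambda(b)(1+o(1))/\pi .
\end{equation}
Now (\ref{pole}) gives the bound in (a) for $|w-b|\ge L$. The remaining values of
$G_b$ are found from these in a bounded number of steps, by solving $KG_b=1_b$ one
column at a time.

\medskip
\noindent{\it Proof of {\rm(b)}.} Let $\eps b$ converge in $U$. Along a
subsequence, $\xi(b)\to\xi_0$ and $\lambda(b)/|\lambda(b)|\to a$. By (\ref{pole})
and Lemma~\ref{reg}(ii) we may also assume that
$$\frac{\pi f_0g_b}{|\lambda(b)|\,\xi'}\longrightarrow\Phi(\xi),$$
where $\Phi$ is holomorphic on $\H\setminus\{\xi_0\}$. By (\ref{residue}) and the
estimate on circle means, $\Phi$ has a simple pole at $\xi_0$ with residue $a$.

Let $H$ belong to the pair $(F_0,G_b)$, and multiply it by $\pi/|\lambda(b)|$. Its
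monodromy around $b$ is $O(1)$. We let it jump, by the same amount, across the
boundary edge of $w_0$, and normalize it to vanish on the rest of $\partial P$. By
(\ref{Hlimit}) it converges to a branch $H_\infty$ of $-\frac12\Im\int\Phi\,d\xi$.
Lemma~\ref{path}, with $\zeta=(\xi-t)/s$, bounds the additive constant and shows
that
\begin{equation}\label{robin}
|H_\infty(t+is)|\le Cs\,|\Phi(t+is)|\qquad\mbox{for }t\in\R,\quad 0<4s<\Im\xi_0 .
\end{equation}

The lemma also provides a path from a small contour around $b$ to $\partial P$ on
which $H$ is bounded. Cut $P$ along this path. Then $H$ is single-valued, and it is
bounded on the cut, on the contour and on $\partial P$. As it has no local extrema,
it is bounded everywhere outside the contour. So $H_\infty$ is a bounded harmonic
function near $\R$. By Fatou's theorem, $s\Phi(t+is)\to0$ as $s\to0$ for almost
every $t$. Now (\ref{robin}) shows that $H_\infty$ has boundary value $0$ almost
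everywhere.

It follows that
$$H_\infty+\tfrac12\Im\bigl(a\log(\xi-\xi_0)+\bar a\log(\xi-\bar\xi_0)\bigr)$$
is a bounded single-valued harmonic function on $\H$ with constant boundary values.
So it is constant, and
$$\Phi(\xi)=\frac a{\xi-\xi_0}+\frac{\bar a}{\xi-\bar\xi_0}.$$
Since $K^{-1}(w,b)=\Re(g_b\Gamma(w))$, this is (b).

\medskip
\noindent{\it Proof of {\rm(c)}.} Choose $\zeta$ with $\zeta(y)=i$ and
$\zeta(x)=it$, where $t\ge e^5$. Apply Lemma~\ref{path} at $y$ to the four pairs
$(F_{w'},G_{b'})$ whose sources are squares at $x$. Let $\gamma$ be the resulting
path.

For each edge $e=(b,w)$ of $\gamma$, apply the lemma again, at $x$, with the map
$-t/\zeta$ and the pair $(F_w,G_b)$. The height is deterministic on $\partial P$.
So, summing (\ref{edgecov}) along this second path,
$$|\Cov(h(x),1_e)|\le Cd(x)\,|f_wg_b|(x)\le
Cd(x)\sum_{w',b'}|F_{w'}(b)G_{b'}(w)| .$$
Summing over $e\in\gamma$ gives
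$$|{\cal C}(x,y)|\le Cd(x)d(y)\sum_{w',b'}|f_{w'}g_{b'}|(y),$$
which is the first inequality in (c).

For the second, let $H$ belong to one of the four pairs. Its sources are adjacent,
so $H$ is single-valued once the edge between them is removed, and we can take
$H=0$ on $\partial P$. On a lattice contour at hyperbolic distance about $4$ from
$x$, Lemma~\ref{path} and part (a) give $|H|\le C/d(x)$. Since $H$ has no local
extrema, the same bound holds outside this contour.

Finally, if $L$ is large, then $d(y)|f_{w'}g_{b'}|(y)$ is at most $C$ times the
oscillation of $H$ on a ball $B(y,cd(y))$. Otherwise Lemma~\ref{reg} and
(\ref{Hlimit}) would produce a nonzero holomorphic function whose primitive has
constant imaginary part. Hence $d(x)d(y)|f_{w'}g_{b'}|(y)\le C$, and
Proposition~\ref{coupling} is proved.

\end{document}
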